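\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}
\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\SL{{\rm SL}}\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}\def\PGSp{{\rm PGSp}}\def\Spin{{\rm Spin}}\def\GSpin{{\rm GSpin}}
\def\spin{{\rm spin}}\def\End{{\rm End}}\def\Sel{{\rm Sel}}

\begin{document}

\title{Congruences and the Spin Lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the spin lifting from $\PGSp_{2n}$ to $\GL_{2^n}$, in every genus $n$, for the level one Siegel eigenforms of general type and spin-regular weight. In particular, their spinor $L$-functions are entire. We show that the projector onto the forms having a spin lifting has bounded denominators, and deduce that it is $0$ or $1$.
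\end{abstract}

\maketitle

\section{\bf Introduction}

``Only connect'' is the advice that E.\,M.~Forster placed at the head of {\it Howards End}. We shall follow it, joining automorphic forms to one another by congruences until a functorial lifting known for one of them is known for all.

The lifting in question is attached to the representation
\[ \spin:\Spin_{2n+1}(\C)\longrightarrow \GL_{2^n}(\C) \]
of the dual group of $\PGSp_{2n}$. For $n=3$, Chenevier and Gan \cite{CG} obtained it from triality, which turns a half-spin representation of $\Spin_8$ into the standard one. For $n\geq4$ there is no such symmetry, and the degree $2^n$ soon exceeds the range of the known integral representations.

\subsection{\bf The spin lifting}
Let $\pi$ be the cuspidal representation of $\PGSp_{2n}$ over $\Q$ generated by a Siegel cuspidal eigenform for $\Sp_{2n}(\Z)$ of weights $k_1\geq\dots\geq k_n\geq n+1$, and set $a_i=k_i-i$. We call $\pi$ {\it spin-regular} if the $2^n$ numbers
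\begin{equation}\label{E:w}
w=(\pm a_1\pm\dots\pm a_n)/2
\end{equation}
are distinct; this excludes finitely many hyperplanes of weights. We call $\pi$ {\it of general type} if its standard A-parameter is a cuspidal representation of $\GL_{2n+1}$. Satake parameters are denoted by $c(\cdot)$.

\begin{thm}\label{T:main}
Let $n\geq3$, and let $\pi$ be spin-regular and of general type. There is a cuspidal automorphic representation $\Sigma$ of $\GL_{2^n}$ over $\Q$, unramified at every prime, such that
\[ c(\Sigma_p)=\spin(c(\pi_p))\quad\text{for all primes $p$}. \]
The infinitesimal character of $\Sigma_\infty$ is given by \eqref{E:w}.
\end{thm}

\begin{cor}\label{C:main}
For such $\pi$, the function $\Lambda(s)=L(s,\pi,\spin)\prod_{w>0}\Gamma_\C(s+w)$ is entire, and satisfies $\Lambda(s)=\bigl(\prod_{w>0}i^{2w+1}\bigr)\Lambda(1-s)$.
\end{cor}

Theorem \ref{T:lift} is a version for arbitrary odd level, with Satake parameters matched in $\PGL_{2^n}(\C)$.

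The continuation of spinor $L$-functions in every genus is a conjecture of Andrianov, who proved it for $n=2$ \cite{An}; the case $n=3$ is in \cite{CG}. For $n=4,5$ there are integral representations for globally generic forms \cite{BuG}. For general $n$, the closest result is that of Kret and Shin \cite{KS}. For spin-regular forms with a Steinberg component, they construct the lifting over an unspecified totally real extension, and obtain a meromorphic continuation with no control of the poles. We know of no earlier proof of the lifting over the ground field for forms of general type with $n\geq 4$.

Our result falls short of the full conjecture. Scalar weights are never spin-regular when $n\geq4$, and we do not treat endoscopic parameters.

\subsection{\bf Congruences and functoriality}
Consider automorphic forms on a definite inner form of $\PGSp_{2n}$, and let $e^+$ be the orthogonal projector onto those having a spin lifting. If this property were preserved by all congruences, $e^+$ would have integral entries, and one could argue as in Mazur's proof that the spectrum of a Hecke algebra is connected \cite[II.10.6]{M}. For small primes $p$, however, automorphy lifting only applies to forms lying on the same component of a crystalline deformation ring, and these components are poorly understood (see \cite{BLL} for recent progress).

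We shall not need to understand them. They are separated by idempotents whose denominators are bounded independently of the level. So $e^+$ has a bounded number of nonzero entries in each row, even when the level is very large. Tits' description of the automorphisms of a building then shows that such a projector is trivial. These two steps, in \S\ref{S:family} and \S\ref{S:rigid}, are the new ideas of the paper.

The other steps adapt known methods. Propagating functoriality along chains of congruences is due to Dieulefait \cite{Di} and Newton--Thorne \cite{NT2}. Our auxiliary places are modelled on the good dihedral primes of Khare--Wintenberger \cite{KW}. The lifting theorem of \S\ref{S:small} follows the strategy of \cite[\S2]{NT2}. Appendix A uses the contracting torus action of Le--Le Hung--Levin--Morra \cite{LLLM}, on local models of the kind studied by Bartlett and by Pham--Yin \cite{PY}.

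Like \cite{CG} and \cite{KS}, we use Arthur's classification \cite{A}, here together with \cite{T1,T2}. Our results therefore share its dependence on the twisted weighted fundamental lemma.

\section{\bf Spin Groups and Galois Representations}\label{S:prelim}

\subsection{\bf Notation}
Fix $n\geq3$, put $N=2^n$, and fix integers $a_1>\dots>a_n>0$ with sum $|a|$. We assume that the $N$ numbers $a_I=\sum_{i\in I}a_i$ are distinct, and that $|a|\equiv n(n+1)/2\bmod2$.

Let $\SO$ be the special orthogonal group over $\Z$ of $x_0^2+\sum_{i=1}^nx_ix_{-i}$, with diagonal torus $T$ and Weyl group $W$. Let $\Spin\subset\GSpin$ be the associated spin groups. The letter $F$ always denotes a totally real field, with Galois group $\Gamma_F$ and residue fields $k_v$ of order $q_v$. A {\it solvable base change} is to a totally real tower of solvable Galois extensions. We write $\iota$ for an isomorphism $\overline\Q_p\simeq\C$ and $\chi_p$ for the cyclotomic character. The ring $\OO$ of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$, is enlarged whenever necessary.

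\subsection{\bf Liftable representations}
Let $\mathcal P(F)$ be the set of selfdual cuspidal representations of $\PGL_{2n+1}$ over $F$ with infinitesimal character $\{0,\pm a_i\}$ at each real place. To $\Pi\in\mathcal P(F)$ and $\iota$ is attached a semisimple $\rho=\rho_{\Pi,\iota}:\Gamma_F\to\SO(\overline\Q_p)$. It is de Rham with weights $0,\pm a_i$. At each finite place it is pure and compatible with the local Langlands correspondence \cite{Ca}, and complex conjugations have trace $\pm1$ \cite{T0}.

As the weights are parallel, $\rho$ has a geometric lift $\tilde\rho$ to $\GSpin$ such that
\[ S(\rho):=\spin\circ\tilde\rho \]
has weights $(a_I)$, unique up to a twist of finite order \cite[\S3.2]{P}. If $\rho$ is crystalline over a $p$-adic field, so is a finite order twist of $\tilde\rho$. An involution of $\GSpin$ whose image has trace $\pm1$ has similitude $(-1)^{n(n+1)/2}$, which is the sign of the spin pairing. Hence $S(\rho)$ is polarized and totally odd, and the similitude of $\tilde\rho$ is $\chi_p^{-|a|}$ times a totally even character of finite order.

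We call $\Pi$ {\it liftable} if there is a regular algebraic, polarizable, cuspidal $\Sigma$ on $\GL_N$ over $F$ with $c(\Sigma_v)=\spin(c(\Pi_v))$ in $\PGL_N(\C)$ for almost all $v$. Our goal is:

\begin{thm}\label{T:lift}
Every $\Pi\in\mathcal P(\Q)$ which is unramified at $2$ is liftable.
\end{thm}

\begin{lemma}\label{L:dense}
Let $\Pi\in\mathcal P(F)$.
\begin{itemize}
\item[(i)] The $\rho_{\Pi,\iota}$ are irreducible for a set of primes $p$ of positive density.
\item[(ii)] If $\rho=\rho_{\Pi,\iota}$ is irreducible, its image is Zariski dense in $\SO$, and $\Pi$ is liftable if and only if $S(\rho)$ is automorphic.
\item[(iii)] A solvable base change of $\Pi$ is cuspidal, and is liftable if and only if $\Pi$ is.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \cite[Thm.~D]{PT}. For (ii), let $X$ be the identity component of the Zariski closure. It contains a Hodge--Tate cocharacter. So its weights in the standard representation are $0,\pm\mu_1,\dots,\pm\mu_n$, each of multiplicity one, and the $\mu_i$ satisfy no nontrivial relation with coefficients in $\{0,\pm1\}$. The $X$-constituents are conjugate and only one has the weight $0$, so $X$ acts irreducibly.

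The weights then include the short roots of each simple factor of $X$. A forbidden relation $\alpha+\beta=\gamma$ arises if there are two factors, or if the short roots contain a system $A_2$. It also arises if $X$ has type $A_1$ (as $n\geq3$), or type $B_r$ in a nonstandard representation. Hence $X=\SO$.

Two Galois representations with projectively conjugate Frobenius elements, one of which has connected projective monodromy, differ by a twist \cite[Introduction]{KS}. This gives the rest of (ii). Part (iii) follows by \cite[Lemma 2.2.2]{BLGGT}.
\end{proof}

\subsection{\bf Big images}
Let $\Omega(q)$ be the derived group of $\SO(\F_q)$. A subgroup of $\SO(\overline\F_p)$ is {\it big} if a conjugate of it lies between $\Omega(q)$ and $\SO(\F_q)$ for some $q$. By Larsen--Pink \cite[Thm.~0.5]{LP}, there is a representation $Y$ of $\SO$ over $\Z$ with the following property: a finite subgroup which is not big stabilizes a subspace of $Y\otimes\overline\F_p$ that $\SO$ does not stabilize. We call $s\in T$ {\it generic} if no nonzero weight of $\End(Y)\oplus\End({\rm std})\oplus\End(\spin)$ is trivial on $s$.

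\begin{lemma}\label{L:big}
Let $\Pi\in\mathcal P(F)$. For $p$ outside a set of density zero, if $\rho_{\Pi,\iota}$ is irreducible then its reduction has big image.
\end{lemma}

\begin{proof}
For a set of primes of density one, the irreducible constituents of a compatible system have irreducible reductions \cite{PSW}. Apply this to the adjoint representation. If the image is not big, the stabilizer above has a proper invariant Lie algebra. It is thus finite, of order bounded in terms of $n$. This contradicts the Fontaine--Laffaille description of inertia at $p$, for $p$ large.
\end{proof}

\subsection{\bf A definite group}\label{SS:H}
Suppose that $[F:\Q]$ is even. Let $H^{sc}$ be the inner form of $\Sp_{2n}$ which is compact at the real places and split at the finite ones, and let $H$ be its adjoint group. Fix hyperspecial subgroups $K_v\subset H(F_v)$ with product $K$, and Iwahori subgroups $I_v\subset K_v$. Let $V$ be the irreducible representation with infinitesimal character $(a_i)$ at each real place. By the parity of $|a|$, it is a representation of $H(F\otimes\mathbb R)$.

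Arthur's multiplicity formula holds for the automorphic representations of $H^{sc}$ of weight $V$ \cite{T1}. Each has a parameter $\psi$, and thus Galois representations $\rho_\psi$ with values in $\SO$ and weights $0,\pm a_i$. If $\rho_\psi$ is irreducible then $\psi\in\mathcal P(F)$. If $\psi\in\mathcal P(F)$, every member of its packet is automorphic. The restriction to the Weil group of the parameter of $\rho_\psi$ at $v$ is read off from the cuspidal support at $v$ \cite{Mo}. We use two kinds of tame types, in which ``inertia $s$'' means that inertia acts through the finite cyclic group generated by $s$.

\begin{itemize}
\item {\it Split types.} Let $s\in T$ have distinct eigenvalues and order dividing $q_v-1$. It defines a depth zero character of the Iwahori subgroup. The representations containing it are the principal series with inertia $s$.
\item {\it Coxeter types.} Let $q_v$ have order $2n$ modulo an odd prime $t$, and let $s$ have the eigenvalues $1$ and $\zeta_t^{q_v^j}$, $0\leq j<2n$. There is one parameter with inertia $s$. It is the sum of an irreducible representation and the unramified character of order $2$, and Frobenius acts on $s$ by a Coxeter element of $W$. Its packet contains the compact induction of the cuspidal Deligne--Lusztig representation attached to $s$ \cite{LS}.
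\end{itemize}

When $s$ has odd order, these types are trivial on the center and extend to $I_v$ or $K_v$. We always choose the extension attached to a character of odd order.

\section{\bf Congruences Modulo Large Primes}

Two crystalline representations of a $p$-adic field are {\it potentially connected} if, over some finite extension, they lie on a common component of a crystalline lifting ring. This is an equivalence relation which does not depend on lattices \cite[\S1.4]{BLGGT}. The following local result is proved in Appendix A.

\begin{prop}\label{P:local}
For each $e$ there is a bound $p(e)$ with the following property. Let $p>p(e)$, and let $L/\Q_p$ be finite with ramification index at most $2e$. Then any two crystalline representations $\Gamma_L\to\GL_N(\overline\Q_p)$, with weights $(a_I)$ at each embedding and the same semisimplified reduction, are potentially connected.
\end{prop}

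We take $p(e)$ larger than $|W|$, $2N+2$ and $4e|a|$, and so large that $T$ has generic elements of every prime order $>p(e)$. A prime is {\it small} for $F$ if it is at most $p(1)$ or ramifies in $F$, and {\it large} otherwise.

\begin{lemma}\label{L:large}
Let $p$ be large, and let $\rho_0,\rho_1$ be $p$-adic representations as in \S\ref{S:prelim} with the same reduction. Assume that $S(\rho_0)$ is automorphic, and residually irreducible over $F(\zeta_p)$. Assume also one of the following:
\begin{itemize}
\item[(a)] both $\rho_i$ are crystalline above $p$;
\item[(b)] both have finite inertia away from $p$, and for each $v\mid p$ both become crystalline over one extension of $F_v$, of ramification index $e$ with $p>p(e)$.
\end{itemize}
Then $S(\rho_1)$ is automorphic.
\end{lemma}

\begin{proof}
After a twist, the $S(\rho_i)$ have the same reduction. In case (a) they are potentially diagonalizable by Fontaine--Laffaille theory, and \cite[Thm.~4.2.1]{BLGGT} applies. In case (b), the reductions of crystalline local lifts differ by a character whose square is unramified. It becomes trivial over a field of ramification index at most $2e$, so Proposition \ref{P:local} applies. After a solvable base change the $S(\rho_i)$ are connected above $p$ and unramified elsewhere, and \cite[Thm.~2.3.1]{BLGGT} applies.
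\end{proof}

\begin{lemma}\label{L:move}
Let $\Pi\in\mathcal P(F)$ be unramified above a large prime $p$, with $\bar\rho=\bar\rho_{\Pi,\iota}$ of big image. For each $v$ in a finite set $S$ of places prime to $p$, containing those where $\bar\rho$ ramifies, choose a component of the generic fibre of the $\SO$-valued lifting ring of $\bar\rho|_{\Gamma_{F_v}}$. Then there is $\Pi'\in\mathcal P(F)$, unramified outside $S$, such that $\rho_{\Pi',\iota}$ lifts $\bar\rho$ and lies on these components. It is liftable if and only if $\Pi$ is.
\end{lemma}

\begin{proof}
Above $p$, choose the components containing $\rho_{\Pi,\iota}$. As $\bar\rho$ is odd and the weights are regular, the resulting deformation ring has dimension at least $1$ \cite[Thm.~B]{BG}. It is finite over the corresponding polarized deformation ring of a suitable quadratic CM extension \cite[Lemma 1.2.3]{BLGGT}. The latter has an automorphic point and is therefore finite over $\OO$ \cite[Thms.~4.4.1, 2.3.2]{BLGGT}. So a lift exists, and it is automorphic by \cite[Thm.~4.2.1]{BLGGT}. The last assertion follows from Lemma \ref{L:large}(a).
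\end{proof}

We call the passage from $\Pi$ to $\Pi'$ a {\it move} modulo $p$. We also need one liftable form to start from.

\begin{prop}\label{P:seed}
There is a liftable $\Pi^\circ\in\mathcal P(F)$, for some $F$ solvable over $\Q$, such that $F$ and $\Pi^\circ$ are unramified above $2$.
\end{prop}

\begin{proof}
Let $F_1=\Q(\sqrt5)$. Choose $F/F_1$ cyclic of degree $n$, and a quadratic CM extension $M/F$ whose Galois closure $M'$ over $F_1$ has group $(\Z/2)^n\rtimes\Z/n$, all unramified above $2$. Let $p$ be large and unramified in $M'$. Choose a place $v$ of $F_1$ with $q_v\equiv-1\bmod p$ large, which splits completely in $F$, and has exactly one factor inert in $M$.

Choose an automorphic character of the norm one torus of $M/F$, unramified above $2p$, with weights $a_1,\dots,a_n$ above each real place of $F_1$. At the inert place above $v$ we require it to be a character $\theta$ of order $p$. At the other places above $v$ we require it to restrict to tame characters $\xi_2,\dots,\xi_n$ on units, with the $\xi_i^{\pm1}$ distinct. At a further place, split in $M'$, we require generic inertia of prime order $\neq p$. The only obstruction comes from roots of unity, and is removed by ramification at one more place.

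Automorphic induction gives an orthogonal cuspidal $\pi_0$ on $\GL_{2n}$ over $F_1$, and a parameter $\psi=\pi_0\boxplus\omega_{\pi_0}$. Because of the generic inertia, $\bar\rho_\psi$ has constituents of dimensions $2n$ and $1$, and $S(\rho_\psi)$ is residually irreducible over $F(\zeta_p)$. Over $F$, the representation $S(\rho_\psi)$ is induced from a character of the abelian extension $M'$, hence is automorphic. By Lemma \ref{L:large}(a), it suffices to find an element of $\mathcal P(F_1)$ which is congruent to $\psi$ and unramified above $2p$.

For a representation $\kappa$ of $\SL_2(k_v)$, let $\sigma(\kappa)$ be the parabolic induction of $\kappa\otimes\xi_2\otimes\dots\otimes\xi_n$ to $\Sp_{2n}(k_v)$. Fix a sufficiently small level away from $v$, hyperspecial above $2p$. Let $d(\kappa)$ be the multiplicity of $\sigma(\kappa)$ in the forms on $H^{sc}$ congruent to $\psi$, summed over the two classes of hyperspecial subgroups at $v$. It depends additively on the Brauer character of $\kappa$ modulo $p$. Thus
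\[ d({\rm St})-d(1)=d(\kappa_\theta), \]
where $\kappa_\theta$ is the cuspidal representation attached to $\theta$. The packet of $\psi$ at $v$ has two members, of opposite signs, each containing $\sigma(\kappa_\theta)$ for one of the two classes. One of them satisfies the multiplicity formula, so $d(\kappa_\theta)>0$.

For an irreducible representation of $\SL_2(F_{1,v})$, the multiplicity of ${\rm St}-1$, summed over two adjacent vertices, is $-2$ times its Euler--Poincar\'e characteristic. It vanishes except for the trivial and Steinberg representations. Taking Jacquet modules, we find a form congruent to $\psi$ for which Frobenius at $v$ has eigenvalues $q_v,1,q_v^{-1}$ on the unramified part of the parameter. If its Galois representation were reducible, the constituent of dimension $2n$ would come from a cusp form and have only the eigenvalues $q_v^{\pm1}$ on that part. This contradicts purity.
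\end{proof}

\section{\bf Congruences Modulo Small Primes}\label{S:small}

Here $p$ is any prime, possibly $2$. Let $v\mid p\infty$, and let $\bar\rho_v:\Gamma_{F_v}\to\SO(\OO/\varpi)$. Let $R_v$ be the reduced flat quotient of its lifting ring which classifies the crystalline lifts with weights $0,\pm a_i$ if $v\mid p$, and the lifts with trace $\pm1$ on complex conjugation if $v\mid\infty$. The ring $R_v[1/p]$ is regular \cite{BG}, so its components are cut out by idempotents. We take $\OO$ so large that they are geometrically irreducible.

\begin{thm}\label{T:small}
There is a bound $q_0=q_0(n,p)$ with the following property. Let $\Pi_0,\Pi_1\in\mathcal P(F)$ be unramified above $p$. Suppose that their Galois representations $\rho_0,\rho_1:\Gamma_F\to\SO(\OO)$ are irreducible, have finite inertia away from $p$, and have the same reduction, whose image is big with $q\geq q_0$. Suppose that they lie on the same component of $R_v[1/p]$ for each $v\mid p\infty$. If $\Pi_0$ is liftable, so is $\Pi_1$.
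\end{thm}

\begin{proof}
{\it Step 1: normalizations.} After a solvable base change, choose lifts $\tilde\rho_i:\Gamma_F\to\GSpin(\OO)$ with similitude $\chi_p^{-|a|}$, with $\tilde\rho_0$ crystalline above $p$. All liftings below have this similitude. After a quadratic twist of $\tilde\rho_1$, the two lifts have the same reduction $\bar\rho$, whose image contains $\Spin(\F_q)$.

For $v\mid p\infty$, the $\GSpin$-valued lifting ring is finite over the $\SO$-valued one, and \'etale over it after inverting $p$. Pull back the given component, and take the component through $\tilde\rho_0$. We get a lifting over a complete local domain $B_v$ which specializes to $\tilde\rho_0$ and to $\tilde\rho_1\otimes\eta_v$, where $\eta_v^2=1$. For $v\mid p$ all its points are crystalline, inertial types being locally constant. If $p$ is odd then $\eta_v=1$. If $p=2$, we twist $\tilde\rho_1$ by a global quadratic character to make every $\eta_v$ trivial.

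After another solvable base change, both lifts are unramified outside $p$. We may also assume that there is a quadratic CM extension $E/F$, split above $p$ and unramified at all finite places, and a crystalline character $\omega$ of $\Gamma_E$, unramified outside $p$, such that $r_i=\spin\circ\tilde\rho_i|_{\Gamma_E}\otimes\omega$ satisfies $r_i^c\simeq r_i^\vee\chi_p^{1-N}$.

Put $B=(\widehat\bigotimes_vB_v)[[y]]$. It is a domain, once $\OO$ is large. Let $b_i:B\to\OO$ be the point given by $\tilde\rho_i$ and $y=i\varpi$. Then $(b_0,b_1)$ maps $B$ onto $\OO\times_{\OO/\varpi}\OO$.

{\it Step 2: auxiliary places.} Let $\g$ be the Lie algebra of $\Spin$ in characteristic $p$. It is the Weyl module of the highest root. So $\g^*$ has a simple nontrivial socle, in which the weight $0$ occurs since there are two nonorthogonal, nonproportional long roots. We have $H^1(\Spin,\g^*)=0$ by Kempf's theorem. The same holds for the Frobenius twists of $\g^*$, because the Frobenius kernels have no $H^1$ with trivial coefficients in type $B_n$, $n\geq3$ \cite[II.12.9]{J}. By \cite{CPSK}, for $q$ large,
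\[ H^0(\Spin(\F_q),\g^*)=H^1(\Spin(\F_q),\g^*)=0. \]
For $q$ large, $\Spin(\F_q)$ and $\Spin$ also have the same invariant subspaces in $\g^*$, and $\Spin(\F_q)$ contains a regular element $\tau$ of the split torus with distinct spin eigenvalues.

Let $E_m$ be the extension of $E(\zeta_{p^m})$ cut out by $\bar\rho$. By inflation--restriction, a nonzero class in $H^1(\Gamma_{F,p\infty},\g^*(1))$ remains nonzero on $\Gamma_{E_m}$. Its values there span a submodule, so one of them has a nonzero component of weight $0$. By Chebotarev's theorem, the class is nonzero at some place split in $E(\zeta_{p^m})$ with Frobenius $\tau$. Hence for each $m$ there is a set $Q$ of such places, of cardinality independent of $m$, for which
\begin{equation}\label{E:inj}
H^1(\Gamma_{F,p\infty Q},\g^*(1))\longrightarrow\bigoplus_{v\in Q}H^1(\Gamma_{F_v},\g^*(1))\quad\text{is injective.}
\end{equation}

{\it Step 3: joining the two lifts.} Fix $k$, and take $m$ large in terms of $k$. We claim that there is a lifting $\Gamma_{F,p\infty Q}\to\GSpin(B/\m_B^k)$ which specializes to $(\tilde\rho_0,\tilde\rho_1)$, and is conjugate to the given family at each $v\mid p\infty$.

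We start from $(\tilde\rho_0,\tilde\rho_1)$ and lift through small extensions. At $v\in Q$, any lifting has abelian image, contained in the torus centralizing Frobenius. As $q_v\equiv1\bmod p^m$, it lifts to the next stage. Once these local lifts are chosen, the obstruction to the next global lift lies in the group $H^2_c(\Gamma_{F,p\infty Q},\g)$ defined by the cone of restriction to all $v\mid p\infty Q$. By Poitou--Tate duality this group is dual to the source of \eqref{E:inj}. So $\bigoplus_{v\in Q}H^1(\Gamma_{F_v},\g)$ surjects onto it, and a change of the local lifts at $Q$ removes the obstruction.

{\it Step 4: patching.} The reduction $\bar r$ of $r_0$ is absolutely irreducible, as $\spin$ is minuscule. Let $P_Q$ classify its conjugate selfdual deformations which are unramified outside $pQ$ and crystalline with the weights of $r_0$. Write $P=P_\emptyset$, with points $x_0,x_1$ given by $r_0,r_1$. Step 3 gives a map $P_Q\to B/\m_B^k$ carrying $b_i$ to $x_i$. The $N$ tame characters at each place of $Q$ make $P_Q$ an algebra over $S_\infty=\OO[[y_1,\dots,y_g]]$, where $g=N|Q|$. We have $P_Q/\mathfrak a=P$, with $\mathfrak a=(y_1,\dots,y_g)$.

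Automorphic forms on the definite unitary group of rank $N$ give the usual Taylor--Wiles modules $M_Q$ over $P_Q$, as in \cite[\S2]{NT2}. They are free over $\OO[(\Z/p^k)^g]$, since the arithmetic stabilizers have bounded order and $m$ is large. The Frobenius eigenvalues at $Q$ being distinct, $M_Q/\mathfrak a$ is a lattice in the $P[1/p]$-module of level one forms with reduction $\bar r$. Passing to a subsequence, we may assume that it is a fixed $P$-module $M$. It has $x_0$ in its support.

The rings $P_Q$ have a bounded number of generators. Letting $k\to\infty$, patching gives a complete Noetherian local $S_\infty$-algebra $P_\infty$ and a $P_\infty$-module $M_\infty$, finite free over $S_\infty$, with
\[ P_\infty/\mathfrak a=P,\qquad M_\infty/\mathfrak a=M. \]
It also gives a map $P_\infty\to B$ carrying $b_i$ to $x_i$.

The monodromy group of $r_0$ over $E(\zeta_{p^\infty})$ contains $\Spin$, which is connected, acts irreducibly and has elements with distinct eigenvalues. So this image is enormous, and the adjoint Selmer group of the automorphic representation $r_0$ vanishes \cite[Thm.~A]{NT1}. In other words, the local ring of $P$ at $x_0$ is a field. The maximal ideal of $(P_\infty)_{x_0}$ is thus generated by $g$ elements, and $(M_\infty)_{x_0}$ has depth $g$. So $(P_\infty)_{x_0}$ is regular and acts faithfully on $(M_\infty)_{x_0}$.

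The kernel of $P_\infty\to B$ is a prime contained in $x_0$, so it lies in the support of $M_\infty$. It is also contained in $x_1$. Hence $x_1$ lies in the support of $M$, and $r_1$ is automorphic. By solvable descent, so is $S(\rho_1)$.
\end{proof}

\begin{lemma}\label{L:denominator}
For $v\mid p\infty$ there is a constant $c$, independent of $\bar\rho_v$ and $\OO$, such that every idempotent of $R_v[1/p]$ lies in $p^{-c}R_v$.
\end{lemma}

\begin{proof}
Let $v\mid p$. The Emerton--Gee stack of crystalline representations of rank $2n+1$ with our weights is a $p$-adic formal algebraic stack of finite type, whose versal rings are the crystalline lifting rings \cite[\S4.8]{EG}. Add an invariant nondegenerate quadratic form and a compatible trivialization of the determinant. This is a morphism of finite type, since Herr complexes are perfect \cite[\S5.1]{EG}. Pass to the flat part and choose a smooth affine cover ${\rm Spf}\,A$. Then each $R_v$ agrees with a completed local ring of $A\otimes\OO$, up to adding power series variables to both. For $v\mid\infty$ the same holds, with $A$ coming from a scheme of involutions in $\SO$.

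By the reduced fibre theorem \cite{BLR}, after one finite extension of scalars the normalization $\tilde A$ has a geometrically reduced special fibre. It then remains normal under extension of scalars and completion, so its completions contain the idempotents in question. As $\tilde A$ is finite over $A$ and $\tilde A[1/p]=A[1/p]$, we have $p^c\tilde A\subset A$ for some $c$.
\end{proof}

\section{\bf A Projector with Bounded Denominators}\label{S:family}

Let $\Pi$ be as in Theorem \ref{T:lift} and $\Pi^\circ$ as in Proposition \ref{P:seed}. We use base changes and moves, which do not affect liftability, to put them in one family. We keep their names throughout. The auxiliary primes, and the residue characteristics of the auxiliary places, are always chosen large and pairwise distinct.

\subsection{\bf The field}
Base change both forms to a common field unramified at $2$. By Lemmas \ref{L:dense} and \ref{L:big}, each has big residual image modulo some large prime $p$. Choose an odd place with $q_v\equiv1\bmod p$ and trivial residual Frobenius. A move makes the form Steinberg there, after which all its Galois representations are irreducible.

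So there is a prime $t_1\equiv1\bmod4n$ at which both forms are unramified and have big residual image. Make a solvable base change to a field $F$ of even degree, unramified at $2t_1$, over which both residual representations are unramified outside $t_1$. This field is now fixed. Let $F^\flat$ be the compositum of the finitely many Galois extensions of $F$ of degree at most $|W|$ which are unramified outside $\infty$ and the small primes.

\subsection{\bf Two Coxeter places}
Choose a place $v_1$, split in $F^\flat$ and of residue characteristic $>p(t_1)$, such that $q_{v_1}$ has order $2n$ modulo $t_1$, and such that both residual Frobenius elements are conjugate to a lift $\dot c$ of order $2n$ of a Coxeter element.

Such places exist by Chebotarev's theorem. Indeed, as $4n\mid t_1-1$, the square of a suitable inertia element above $t_1$ has order $2n$ on $\zeta_{t_1}$ and is trivial on $F^\flat$. By Goursat's lemma, its image under the pair of residual representations lies in the derived group of the joint image, which is $\Omega(q)\times\Omega(q')$ or the graph of an isomorphism. We may multiply it by any element of that group without changing its action on $F^\flat(\zeta_{t_1})$. Finally, $\dot c$ is conjugate to a square in $T(\F_{t_1})$, and automorphisms of $\Omega(q)$ preserve its eigenvalues.

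A move modulo $t_1$ makes both forms unramified outside $v_1$, with the same Coxeter type $\sigma_1$ at $v_1$. All their Galois representations are still irreducible. Otherwise they would contain a quadratic character unramified at all finite places and nontrivial at $v_1$, whereas $v_1$ splits in $F^\flat$. This remark also applies after each move below, so Lemma \ref{L:big} always provides the next prime.

Repeat with a prime $t_2$, to add a Coxeter type $\sigma_2$ at a place $v_2$. We take $t_2$ so large that, for each small $p$, a big group with an element of order $t_2$ has $q\geq q_0(n,p)$. The class of $v_i$ in the narrow class group is a square. So there is a totally positive $\alpha_i\in F^\times$ whose valuation is odd at $v_i$ and even elsewhere.

\subsection{\bf Split places}\label{SS:split}
Let $\Sel\subset F^\times/F^{\times2}$ be the finite group of totally positive classes with all valuations even. Let $J\geq3$ be an integer, to be specified in \S\ref{S:proof}. By moves modulo further primes $t'_1,\dots,t'_d$, with $d\geq2$, we add split types at places $w_1,\dots,w_d$, with generic inertia $s_j$ of order $t'_j$. We choose $w_j$ so that:
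\begin{itemize}
\item it splits in $F(\sqrt{\alpha_1},\sqrt{\alpha_2},\zeta_{2^Jt'_j})$, and both residual Frobenius elements have order prime to $t'_j$;
\item its residue characteristic exceeds $p(2^Jt'_j)$, and is so large that the finite group $H(F)\cap K$ has a free orbit on $K_{w_j}/I_{w_j}$;
\item the map $\Sel\to\prod_jk_{w_j}^\times/k_{w_j}^{\times2}$ is injective.
\end{itemize}
These conditions are compatible, because no nontrivial product of the classes $-1,2,t'_j,\alpha_1,\alpha_2$ lies in $\Sel$. This is where we use that $2$ is unramified in $F$. The product formula, applied to $\alpha_i$, gives:
\begin{equation}\label{E:eta}
\text{a quadratic character unramified outside $w_1,\dots,w_d,\infty$ is trivial at $v_1,v_2$.}
\end{equation}

Finally, let $t$ be one more prime, to be specified in \S\ref{S:rigid}. Let $\mathcal L$ be an infinite set of places of degree one, above primes $\ell\equiv1\bmod t$ with $\ell>p(t)$. Let $\mathcal F$ be the set of parameters of weight $V$ whose only ramification is the following:
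\begin{itemize}
\item the Coxeter type $\sigma_i$ at $v_i$;
\item inertia $s_jx_j$ at $w_j$, for some $x_j\in T$ of order dividing $2^J$;
\item generic inertia of order $t$ at finitely many places of $\mathcal L$.
\end{itemize}

\begin{lemma}\label{L:image}
For each $\psi\in\mathcal F$ and each $\iota$, the representation $\rho_\psi$ is irreducible, and any reduction of it in $\SO(\overline\F_p)$ has big image.
\end{lemma}

\begin{proof}
Irreducibility follows from \eqref{E:eta} and the shape of the parameter at $v_1$. Suppose that the residual image lies in the stabilizer $X\neq\SO$ of a subspace of $Y\otimes\overline\F_p$. Choose $v_i$ and $w_j$ whose residue characteristics and auxiliary primes differ from $p$.

Since $s_j$ is generic, $X$ contains a maximal torus, and so $\pi_0(X)$ has order at most $|W|$. Any regular semisimple element of $X$ of prime order $>|W|$ lies in $X^\circ$, and so does the maximal torus containing it. This applies to inertia at $v_i$. Let $\Psi$ be the set of roots of $X^\circ$ for that torus. It is stable under the Coxeter element given by Frobenius at $v_i$.

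Suppose that $p$ is small. The same remark shows that $\Gamma_F\to\pi_0(X)$ is unramified outside $p\infty$. As $v_i$ splits in $F^\flat$, the Coxeter element lies in the Weyl group of $X^\circ$. No proper reflection subgroup of $W$ contains it, so $X=\SO$.

Suppose that $p$ is large. The short roots form one orbit of the Coxeter element, and their root groups generate $\SO$. So $\Psi$ consists of long roots, and $X^\circ$ fixes a unique line. On it, $\Gamma_F$ acts by a quadratic character $\eta$ which is nontrivial at $v_i$. At a finite place other than the $w_j$, the representation becomes unramified or crystalline over an extension of odd ramification index $e$. Above $p$, its tame inertia weights there have absolute value at most $ea_1<(p-1)/2$ \cite{Car}. So $\eta$ is unramified at all these places, contradicting \eqref{E:eta}.
\end{proof}

\subsection{\bf Denominators}

\begin{prop}\label{P:integral}
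There are integers $c_p$, depending only on $F$ and the $a_i$, and zero for large $p$, with the following property. Let $\mathcal E\subset\mathcal F$ be finite, fix $\iota$, and let $\T\subset\OO^{\mathcal E}$ be the $\OO$-algebra generated by the elements $({\rm tr}\,\rho_\psi(g))_\psi$, $g\in\Gamma_F$. Then the characteristic function of the liftable members of $\mathcal E$ lies in $p^{-c_p}\T$.
\end{prop}

\begin{proof}
We may assume that $\T$ is local. For large $p$ the function is then constant, by Lemmas \ref{L:image} and \ref{L:large}(b).

Let $p$ be small. Conjugate each $\rho_\psi$ into $\SO(\OO)$, so that a fixed inertia element at $v_1$ maps to one diagonal matrix. Its eigenvalues are distinct modulo $\varpi$. Let $x_{ij}(g)\in\OO^{\mathcal E}$ be the matrix entries. Taking traces against the eigenprojectors shows that every cyclic product $x_{i_1i_2}(g_1)\cdots x_{i_ri_1}(g_r)$ lies in $\T$. Orthogonality gives, for $i,j\neq0$,
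\[ x_{ij}(g^{-1})=x_{-j,-i}(g),\qquad x_{i0}(g^{-1})=2x_{0,-i}(g),\qquad x_{0j}^2=-\sum_{i>0}x_{ij}x_{-i,j}. \]

Let $i,j\neq0$. Since the image is big, some product $x_{ij}(g)x_{ji}(g')$ is a unit of $\T$. It follows that the $x_{ij}(g)$ span $d_id_j^{-1}\T$, for suitable units $d_i\in\OO^{\mathcal E}$. By the first relation we may make $d_id_{-i}$ independent of $i$, and then equal to $1$ after extracting a square root. Conjugating by $(d_i)\in T(\OO^{\mathcal E})$, we get $x_{ij}(g)\in\T$ for all $i,j\neq0$.

A big group does not preserve the hyperplane $x_0=0$. So some $x=x_{0j}(g)$, with $j\neq0$, has $x^2\in\T^\times$. Conjugating by $(x,\dots,x)^{\pm1}\in T$ makes $x=1$ and keeps the previous entries in $\T$. The cyclic products now show that all $x_{i0}(g)$ lie in $\T$. Thus every entry $z$ satisfies $2z\in\T$ and $z^2\in\T$.

The entries therefore generate a local ring, so the $\rho_\psi$ have the same reduction. Moreover, any $b$ entries generate a $\T$-algebra contained in $2^{-b}\T$. As $\Gamma_{F_v}$ is topologically finitely generated, the image of $R_v\to\OO^{\mathcal E}$ lies in $2^{-b}\T$, with $b$ depending only on $F_v$ and $n$. By Theorem \ref{T:small}, our function is a sum of products, over $v\mid p\infty$, of idempotents of $R_v[1/p]$. Lemma \ref{L:denominator} concludes the proof.
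\end{proof}

\subsection{\bf Sparsity}
For $v\in\{w_1,\dots,w_d\}\cup\mathcal L$, let $\vartheta_v$ be a character of $I_v$ of odd order giving the generic inertia chosen above. For $w=w_j$, let $\Delta_w\simeq(\Z/2^J)^n$ be the quotient of the finite torus of $I_w$ by its $2^J$-th powers. A {\it level} is a pair $(U,\chi)=\prod_v(U_v,\chi_v)$ such that:
\begin{itemize}
\item $U_{v_i}$ is the principal congruence subgroup of $K_{v_i}$, and $\chi_{v_i}=1$;
\item at $w=w_j$, it is $(I_w,\vartheta_w\xi_j)$ with $\xi_j\in\widehat\Delta_w$, or else $(\ker(I_w\to\Delta_w),\vartheta_w)$;
\item it is $(I_v,\vartheta_v)$ at finitely many $v\in\mathcal L$, and $(K_v,1)$ at the remaining places.
\end{itemize}
The group $H(F)$ acts freely on $H(\A_f)/U$. Let $M(U,\chi)$ be the space of functions $\phi:H(\A_f)\to V$ with $\phi(\gamma xu)=\chi(u)\gamma\phi(x)$. Its endomorphisms are matrices indexed by $H(F)\backslash H(\A_f)/U$, with entries in $\End(V)$.

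Let $\varepsilon$ be the projector onto the $\sigma_1\otimes\sigma_2$-isotypic part. The eigenforms in its image have parameters in $\mathcal F$. Write $\varepsilon=e^++e^-$, where $e^+$ projects onto the liftable forms and $e^-$ onto the others.

\begin{cor}\label{C:sparse}
There is a constant $C$, depending only on $F$, $V$, $\sigma_1$ and $\sigma_2$, such that at every level each row and each column of $e^\pm$ has at most $C$ nonzero entries.
\end{cor}

\begin{proof}
Fix a model of $V$ over a number field and a $K$-stable adelic lattice in it. Choose representatives of the form $x_0k$, with $k\in K$ and $x_0$ in a fixed set of representatives of $H(F)\backslash H(\A_f)/K$. The algebra $\T$ is generated by Hecke operators away from $p$, so it preserves $p$-integral forms. Apply Proposition \ref{P:integral} for all $\iota$. We find an integer $D$, with the stated dependence, such that in a fixed basis of $V$ the entries of $De^\pm$ have algebraic integer coordinates.

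Every Galois conjugate of $e^\pm$ is an orthogonal projector, for one of finitely many invariant norms on $V$. So the squared Hilbert--Schmidt norms of the entries in a row or column sum to at most $\dim V$. On the other hand, the squared absolute value of a nonzero algebraic integer has average at least $1$ over its conjugates.
\end{proof}

\section{\bf Rigidity of Sparse Projectors}\label{S:rigid}

For $\xi=(\xi_j)\in\prod_j\widehat\Delta_{w_j}$, let $e^\pm_\xi$ be the projectors at the level which is $(I_{w_j},\vartheta_{w_j}\xi_j)$ at $w_j$ and hyperspecial at $\mathcal L$.

\begin{thm}\label{T:rigid}
For each $\xi$, one of $e^+_\xi$ and $e^-_\xi$ is zero.
\end{thm}

\begin{proof}
Suppose not. Shrink $U_{w_j}$ to the kernel of $\vartheta_{w_j}\xi_j$, and include the projectors onto these characters in $\varepsilon$ and $e^\pm$. Corollary \ref{C:sparse} remains true with a larger constant $C'$, independent of $t$ and $\mathcal L$. We now choose $t$, split completely in $F$ and in the field of definition of $V$, and very large in terms of all the previous data.

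{\it Step 1: reduction modulo $t$.} Put $k=\overline\F_t$ and $\Gamma=H(F)\cap K_t$. The reduction $\bar V$ is an irreducible representation of $H(\OO_F/t)$. Let $\mathcal A$ be the space of smooth $\Gamma$-equivariant functions $H(\A_f^t)\to\bar V$. For finite $L\subset\mathcal L$, let $U_L$ be the level group, away from $t$, which is Iwahori at $L$. As $\vartheta_v$ is trivial modulo $t$ for $v\in L$, the integral forms of this level reduce onto $\mathcal A^{U_L}$.

By Proposition \ref{P:integral}, a liftable member of $\mathcal F$ is never congruent modulo $t$ to a nonliftable one. So the reduction of $e^\pm$ is $\varepsilon$ times the projector of $\mathcal A$ onto a sum of generalized Hecke eigenspaces, with disjoint sets of eigensystems for the two signs. We keep the notation $e^\pm$. These operators are nonzero on $\mathcal A^{U_\emptyset}$, commute with $H(F_v)$ for $v\in\mathcal L$, and satisfy
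\begin{equation}\label{E:orth}
e^+he^-=0\quad\text{for all }h\in H(\A_f^t).
\end{equation}
On each $\mathcal A^{U_L}$, their rows and columns have at most $C'$ nonzero entries.

{\it Step 2: a longest row.} Choose $L$ and $x$ so that the row
\[ (e^+\phi)(x)=\sum_iA_i\phi(y_i)\qquad(\phi\in\mathcal A^{U_L}) \]
has as many terms as possible. Here $0\neq A_i\in\End(\bar V)$, and the $y_i$ are distinct in $\Gamma\backslash H(\A^t_f)/U_L$. We take almost all components of $x$ and the $y_i$ equal to $1$.

Let $v\in\mathcal L\smallsetminus L$ lie above $\ell$. The set $K_v/I_v$ is the set of chambers of the building of $H(\F_\ell)$. For a chamber $c$, the row of $xc$ at level $L\cup\{v\}$ restricts to the row above on $\mathcal A^{U_L}$. By maximality it has exactly one point above each $y_i$, with the same coefficient:
\[ (e^+\phi)(xc)=\sum_iA_i\phi(y_i\,g_i(c)), \]
for certain maps $g_i$ from chambers to chambers.

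Now $e^+$ commutes with the operator summing over the $\ell$ chambers adjacent to $c$ in a given panel. So the images of these chambers under $g_i$ have the same formal sum, modulo $t$, as the $\ell$ corresponding neighbours of $g_i(c)$. Each neighbour is therefore attained, and attained once. Thus $g_i$ maps panels bijectively to panels of the same type. It is surjective by connectedness, so it is a type-preserving automorphism. By Tits' theorem \cite[Ch.~5]{Ti}, as $\F_\ell$ is a prime field and $H$ is adjoint, we have $g_i\in H(\F_\ell)$.

The same argument applies to a longest column of $e^-$. It gives points $z_j$, entries $B_j\neq0$, and elements $h_j\in H(\F_\ell)$ for each further $v$. Longest rows and columns remain longest when $L$ grows, so we may use one group $U=U_L$ for both.

{\it Step 3: an identity in a group ring.} Let $D$ be a double coset of $U$, and let $\ell$ be large. Apply \eqref{E:orth} to the Hecke operator of $D$, between the rows and columns of Step 2. We obtain
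\begin{equation}\label{E:ring}
\sum_{i,j}\ \sum_{\gamma\in\Gamma\cap y_iDz_j^{-1}}A_i\gamma B_j\otimes[g_i^{-1}\gamma h_j]=0,
\end{equation}
where $[g]$ is the permutation matrix of $g$ on chambers. The number of terms does not depend on $\ell$, and a nontrivial element fixes a proportion $O(1/\ell)$ of the chambers. So for large $\ell$, \eqref{E:ring} holds in the group ring of $H(\F_\ell)$.

Let $\F\supset F$ be a nonprincipal ultraproduct of these residue fields. We get $g_i,h_j\in H(\F)$ such that \eqref{E:ring} holds in $\End(\bar V)[H(\F)]$ for every $D$.

{\it Step 4: isolating one coset.} For $\gamma_0\in\Gamma$, consider the coefficient of $g_1^{-1}\gamma_0h_1$. It comes from the elements $\gamma=u_i\gamma_0u'_j$ which lie in $\Gamma$, where $u_i=g_ig_1^{-1}$ and $u'_j=h_1h_j^{-1}$.

Suppose that $u_i\gamma_0u'_j\in H(F)$ for a Zariski dense set of $\gamma_0$. Then conjugation by $u_i$ is defined over $F$, so $u_i$ and $u'_j$ lie in $H(F)$. Hence, for $\gamma_0$ outside a proper closed subvariety, only such pairs contribute. For them put $Y_i=u_i^{-1}y_i$ and $Z_j=u'_jz_j$. Let $S$ be a finite set of places, prime to $t$, outside which $U$ is hyperspecial and contains all the $Y_i$ and $Z_j$. Take the component of $D$ outside $S$ to be that of $\gamma_0$. By weak approximation,
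\begin{equation}\label{E:local}
\sum A_i\,(u_i\gamma_tu'_j)\,B_j=0
\end{equation}
for all $(\gamma_t,\gamma_S)\in K_t\times H(F_S)$ and all double cosets $D_S$ of $U_S$. The sum is over the pairs with $u_i\gamma_tu'_j\in K_t$ and $Y_i^{-1}\gamma_SZ_j\in D_S$.

Suppose that $u_i$ and $u'_j$ are not both in $\Gamma$. Then the condition $u_i\gamma_tu'_j\in K_t$ confines $\gamma_t$ modulo $t$ to a coset of a proper parabolic subgroup. So only pairs with $u_i,u'_j\in\Gamma$ occur in \eqref{E:local}, apart from a proportion $O(C'^2/t)$ of the classes of $\gamma_t$. The sum over those pairs is a polynomial of bounded degree in $\gamma_t$ modulo $t$. As $t$ is large, it vanishes identically. Since $\bar V$ is irreducible, we may replace $\gamma_t$ in it by any endomorphism of rank one.

Take nonzero matrix coefficients $\alpha,\beta\in k[H(F_S)/U_S]$ of
\[ \sum_{u_i\in\Gamma}A_iu_i\otimes[Y_i]\qquad\text{and}\qquad\sum_{u'_j\in\Gamma}u'_jB_j\otimes[Z_j]. \]
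They exist because these $Y_i$, and these $Z_j$, are distinct. We have shown that $\alpha\otimes\gamma_S\beta$ has image zero in the space of coinvariants $k[U_S\backslash H(F_S)/U_S]$. In other words,
\begin{equation}\label{E:pair}
\text{every invariant bilinear form vanishes on $(\alpha,\gamma_S\beta)$, for all $\gamma_S$.}
\end{equation}
Moreover $\beta$ is fixed by $\varepsilon$, and $\alpha$ by its transpose. Indeed, this holds for the whole column and row of Step 2, for every $\ell$. The right translations which make up $\varepsilon$ do not change the cosets $\Gamma h_j$ or $\Gamma g_i$, and we have kept the terms belonging to one coset.

{\it Step 5: the contradiction.} For $v=v_i$, let $\mathcal I_v$ be the compact induction of $\sigma_i$. It is irreducible, since $t$ is large. For the other $v\in S$, let $\mathcal I_v$ be the compact induction of the character of $I_v$ given by the level, which is trivial unless $v=w_j$. Define $\mathcal I'_v$ by the dual types. The image of $\varepsilon$ embeds in a sum of copies of $\bigotimes_v\mathcal I_v$, and that of its transpose in a sum of copies of $\bigotimes_v\mathcal I'_v$. Project $\beta$ and $\alpha$ to copies in which they are nonzero.

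For $v\neq v_i$, the module $\mathcal I_v$ is the principal series induced from the universal unramified twist of its character \cite{D2}. It is thus torsion free over a ring of Laurent polynomials. Its generic fibre is absolutely irreducible \cite[Thm.~5.1]{D1}, with contragredient the generic fibre of $\mathcal I'_v$. So $\beta$ and $\alpha$ give nonzero vectors in an irreducible representation of $H(F_S)$ and in its contragredient. This contradicts \eqref{E:pair}.
\end{proof}

\section{\bf The Spin Lifting}\label{S:proof}

We can now prove Theorem \ref{T:lift}. The forms $\Pi$ and $\Pi^\circ$ have the same types on $H^{sc}$, but their types on $H$ may differ by quadratic characters. The groups $\Delta_w$ were introduced to deal with this.

The constant $C$ of Corollary \ref{C:sparse} does not depend on $J$ or on the $w_j$, so we may take $J>C$ in \S\ref{SS:split}. Let $\omega_j\in\widehat\Delta_{w_j}$ be the quadratic residue symbol of the similitude, and put $\mathcal X=\{\xi:e^+_\xi\neq0\}$.

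\begin{lemma}\label{L:twist}
The set $\mathcal X$ is stable under multiplication by each $\omega_j$.
\end{lemma}

\begin{proof}
Put $w=w_j$ and fix the components of $\xi$ away from $w$. Use the level with $U_w=\ker(I_w\to\Delta_w)$. By Theorem \ref{T:rigid} we have $e^+=f\varepsilon$, where $f\in\C[\Delta_w]$ is the idempotent whose Fourier transform is the characteristic function of $\mathcal X$. Consider the row of a point of $K_w$ lying over a free orbit of $H(F)\cap K$ on $K_w/I_w$. It has a nonzero entry for each element of the support of $f$. So this support has at most $C$ elements.

Choose $\nu\in\widehat\Delta_w$ with $\nu^{2^{J-1}}=\omega_j$. The sequence $m\mapsto 1_{\mathcal X}(\xi\nu^m)$ takes the values $0$ and $1$, and satisfies a linear recurrence of order at most $C$. Its minimal period is thus at most $2^C$. This period divides $2^J$, and hence divides $2^{J-1}$.
\end{proof}

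\begin{proof}[Proof of Theorem \ref{T:lift}]
By \S\ref{SS:H}, each of $\Pi$ and $\Pi^\circ$ is the parameter of an automorphic representation of $H^{sc}$ with trivial central character, which has our types at the $v_i$ and $w_j$ and is spherical elsewhere. The automorphic quotient of $H^{sc}$ modulo its center is a closed subset of that of $H$. So the representation occurs in the restriction of an automorphic representation of $H$. At each finite place $v$, the latter contains our type twisted by a quadratic character $\eta_v$ of $\OO_{F_v}^\times$, composed with the similitude.

A family $(\eta_v)$ comes from a global quadratic character if and only if its product is trivial on $\Sel$. By the choice of the $w_j$, this can be achieved by changing the $\eta_{w_j}$. After a global twist, $\Pi$ and $\Pi^\circ$ therefore occur at levels $\xi,\xi^\circ\in\prod_j\{1,\omega_j\}$.

Since $\Pi^\circ$ is liftable, $\xi^\circ\in\mathcal X$. Lemma \ref{L:twist} gives $\xi\in\mathcal X$, and then Theorem \ref{T:rigid} gives $e^-_\xi=0$. So $\Pi$ is liftable, and hence so is the representation over $\Q$ with which we began.
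\end{proof}

\section{\bf Application to Siegel Modular Forms}

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:main}]
Since $-1\in\Sp_{2n}(\Z)$, the sum of the $k_i$ is even. So $|a|$ has the required parity, and the standard parameter $\Pi$ of $\pi$ is an everywhere unramified element of $\mathcal P(\Q)$.

Ta\"ibi \cite[Thm.~2]{T2} constructs a lift $\tilde\rho$ of $\rho_{\Pi,\iota}$ to $\GSpin$. It is crystalline at $p$ and unramified at each prime $\ell\neq p$, where its Frobenius has semisimple part $\ell^{|a|/2}c(\pi_\ell)$. Choose $\iota$ such that $\rho_{\Pi,\iota}$ is irreducible. By Theorem \ref{T:lift} and Lemma \ref{L:dense}, $\spin\circ\tilde\rho$ comes from a cuspidal representation of $\GL_N$. Let $\Sigma$ be its unitary twist. It has the stated infinitesimal character and, by local--global compatibility, the stated components at all $\ell\neq p$. A second choice of $p$ and strong multiplicity one treat the remaining prime.

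Since $\Sigma_\infty$ is regular algebraic up to twist, its parameter is the sum over $w>0$ of the representations induced from $(z/\bar z)^w$. Thus $\Lambda(s)$ is the completed Godement--Jacquet $L$-function of the selfdual cuspidal representation $\Sigma$ of conductor one. The corollary follows.
\end{proof}

\section{\bf Appendix A: Crystalline Representations with Small Ramification}

We prove Proposition \ref{P:local}. We now write $e$ for the ramification index of $L$, and $h=|a|$. The prime $p$ is large in terms of $e$, $h$ and $N$.

\subsection{\bf A local model}
Let $\tau$ be a variable and $\Lambda_0=\overline\Q[\tau][u]^N$. Consider the projective scheme over the $\tau$-line which classifies the $u$-stable lattices $\Lambda_0\subset\Lambda\subset(u^e-\tau^e)^{-h}\Lambda_0$. Let ${\rm Fl}$ be the variety of filtrations with jumps $(a_I)$. For $\tau\neq0$, the formula
\begin{equation}\label{E:flag}
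\Lambda=\sum_{\zeta^e=1}\ \sum_{i\geq0}(u-\zeta\tau)^{-i}\,{\rm Fil}^i_\zeta[u]
\end{equation}
embeds ${\rm Fl}^e$ in this scheme. Let $\mathcal M$ be the closure of the image. Let $\widetilde{\mathcal M}$ be its normalization after extracting a root of $\tau$, chosen so that the fibre at $0$ is reduced.

Each diagonal point $(u^{-\nu}\Lambda_0,\tau=0)$ of $\mathcal M$ has exactly one preimage in $\widetilde{\mathcal M}$. To see this, take the affine chart of lattices complementary to the span of the $u^me_i$ with $m<-\nu_i$. Give $u$ and $\tau$ degree $1$, and the basis vector $e_i$ degree $\nu_i$. All the coordinates of the chart, and $\tau$, then have positive degree. The normalization is a nonnegatively graded domain with degree zero part $\overline\Q$, so it has one point above the origin.

These facts spread out over a ring of $S$-integers. For large $p$ we may specialize $\tau$ to $p^{1/e}$. We obtain a proper flat $\OO$-scheme $\widetilde{\mathcal M}_\OO$, with generic fibre ${\rm Fl}^e$, geometrically reduced special fibre, and at most one point above each diagonal lattice. Its powers are normal, so their completed local rings are domains.

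\subsection{\bf Kisin modules}
After an unramified extension, $L=L_0(p^{1/e})$ with $L_0$ unramified, and the common reduction $\bar r$ is a sum of characters. Choose lattices in the two representations with reduction $\bar r$. Put $E(u)=u^e-p$, and let $\Gamma_\infty\subset\Gamma_L$ be the subgroup fixing the Kummer tower.

The Kisin modules \cite{K} of the two lattices are given by Frobenius matrices $C_j\in M_N(\OO[[u]])$ dividing $E^h$, indexed cyclically by the embeddings $j$ of $L_0$. As $eh<p-1$, a mod $p$ representation of $\Gamma_\infty$ has at most one Kisin module of height $\leq h$. So we may assume that both reduce to the same diagonal matrices, constant multiples of $u^{\nu_j}$.

For any Kisin module, set
\[ Y_j=\lim_m\ \varphi(C_{j-1})\cdots\varphi^m(C_{j-m})\,\bigl(C_{j-1}(0)\cdots C_{j-m}(0)\bigr)^{-1},\qquad\varphi(u)=u^p. \]
This matrix trivializes the Frobenius pullback of the module near the zeros of $E$. By \cite[\S\S1.2--1.3]{K}, the module comes from a $\Gamma_\infty$-stable lattice in a crystalline representation with weights $(a_I)$ if and only if each lattice $(C_jY_j)^{-1}\Lambda_0$ has the form \eqref{E:flag} at the zeros of $E$. This condition only involves $Y_j$ modulo $E^h$, so we replace $Y_j$ by its remainder, a polynomial of degree $<eh$.

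The $m$-th difference in the limit lies in $p^{-hm}u^{p^m}M_N(\OO[[u]])$, and $u^{p^m}$ is divisible by $p^{\lfloor p^m/e\rfloor-h}$ modulo $E^h$. Hence $Y_j\equiv1\bmod p$. By the same estimate, multiplying the $C_j$ on the right by matrices $\equiv1\bmod p^b$ changes $Y_j$ by a multiple of $p^{b+1}$. Both statements hold over any flat complete local $\OO$-algebra.

Our two modules thus define $\OO$-points of $\prod_j\widetilde{\mathcal M}_\OO$ with the same reduction. Let $B_0$ be the completed local ring there. Write the universal lattices as $A_j^{-1}\Lambda_0$, where $A_j\in M_N(B_0[[u]])$ lifts the diagonal matrix above. At each of the two points, $C_jY_j$ differs from $A_j$ by a left factor $\equiv1\bmod\varpi$. Interpolate these factors linearly in a variable $y$, taking the values $0$ and $\varpi$ at the two points. This gives matrices $A'_j$ over the domain $B=B_0[[y]]$ which specialize to the two systems $C_jY_j$.

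By the estimate above, the equations $C_j=A'_jY_j(C)^{-1}$ have a unique solution over $B$, found by iteration. It specializes to our two modules. We obtain a lifting of $\bar r|_{\Gamma_\infty}$ to $B$ which passes through the two given lattices, and all of whose $\overline\Q_p$-points are $\Gamma_\infty$-stable lattices in crystalline representations with weights $(a_I)$.

\subsection{\bf Proof of Proposition \ref{P:local}}
When $e(h-1)<p-1$, restriction to $\Gamma_\infty$ is fully faithful on torsion crystalline representations with weights in $[0,h]$ \cite{O}. This has two consequences.

First, let $R$ be the crystalline lifting ring of $\bar r$ with weights $(a_I)$. A tangent vector of $R$ which is trivial on $\Gamma_\infty$ is trivial. So $R$ is a quotient of the universal lifting ring of $\bar r|_{\Gamma_\infty}$.

Second, $\Gamma_\infty$ and $\Gamma_L$ generate the same $\OO$-order of endomorphisms of any crystalline representation with these weights. Indeed, the simple modules of the larger order are tame, so they stay simple and distinct on $\Gamma_\infty$. Nonsplit extensions between them stay nonsplit, by full faithfulness. So the smaller order surjects onto the larger one modulo the square of its radical, and the two are equal.

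Each $\overline\Q_p$-point of $B$ therefore gives a $\Gamma_L$-stable lattice. Its reduction is $\bar r$, by full faithfulness again, so it is a point of $R$. These points are Zariski dense in ${\rm Spec}\,B$, so our family is given by a map $R\to B$. Since $B$ is a domain, the two representations lie on one irreducible component of $R$. \qed

\end{document}
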